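\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\title{The descending chain condition for canonical volumes in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
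\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{PROP}[theo]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cln}{Claim}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove, without assuming resolution of singularities, that the canonical volumes of smooth projective $n$-folds of general type satisfy the descending chain condition in all characteristics larger than a constant depending only on $n$.
\end{abstract}

\maketitle

\section{Introduction}

The canonical volume
\[
\vol(K_X)=\limsup_{m\to\infty}\frac{h^0(X,mK_X)}{m^n/n!}
\]
is the basic birational invariant of a smooth projective $n$-fold $X$ of general type. It is an integer for curves and surfaces, but need not be one when $n\ge3$. In characteristic zero, Hacon--McKernan \cite{HM}, Takayama \cite{Takayama} and Tsuji \cite{Tsuji} bounded it below by a positive constant depending only on $n$. Hacon, McKernan and Xu \cite{HMX13}, \cite{HMX14} then proved that the set of its values satisfies the descending chain condition (DCC). This is a case of a conjecture of Koll\'ar \cite{Kol}, and it is a main ingredient in the boundedness of moduli of varieties of general type. The same statement is expected in positive characteristic.

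\begin{conj}[\textup{cf.~\cite{Kol}, \cite{HMX13}}]\label{conj}
Fix a positive integer $n$. The canonical volumes of smooth projective $n$-folds of general type over algebraically closed fields of positive characteristic satisfy the DCC.
\end{conj}

The logarithmic version for surfaces is due to Alexeev \cite{Alexeev} (see also \cite{HK}). Uniform bounds for pluricanonical maps were obtained by Ekedahl \cite{Ekedahl} for surfaces and by Zhang \cite{Zhang} for threefolds, the latter under restrictions on the characteristic.

The proof in characteristic zero has two parts. One first shows that varieties of bounded volume are birationally bounded. One then resolves the singularities of the resulting family and applies the invariance of plurigenera \cite{Siu}. The second part does not carry over to characteristic $p$, even when $p$ is large compared with $n$. The degree of the family grows with the volume, so it is not small compared with $p$. Its generic member is not known to have a smooth model, even if a dense set of closed members do. Moreover, plurigenera can jump in smooth families \cite{Suh}.

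We replace the second part by a semicontinuity theorem (Theorem \ref{thm:lsc}). Starting from a smooth model of one member, we construct twisted pluricanonical forms on the general member using products and the Cartier operator. These operations control the poles along all divisorial valuations at once, so no model of the generic member is needed. This gives the following result, in which the characteristic is arbitrary. It is the analog of \cite[Theorem 1.9]{HMX13} for varieties without boundary.

\begin{PROP}[Proposition \ref{prop:bounded}, Corollary \ref{cor:fixed m}]\label{introprop}
Fix positive integers $n$, $d$ and $m$, and consider smooth projective $n$-folds $X$ of general type over algebraically closed fields of positive characteristic. The volumes $\vol(K_X)$ satisfy the DCC in each of the following classes:
\begin{enumerate}[label=$(\arabic*)$]
\item those $X$ that are birational to a projective variety of degree at most $d$;
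\item those $X$ for which $|mK_X|$ defines a birational map.
\end{enumerate}
\end{PROP}

The first part, on the other hand, can be reduced to varieties whose degree is bounded in terms of $n$ alone. We carry this out in Section \ref{sec:birational}, and thereby settle Conjecture \ref{conj} outside finitely many characteristics in each dimension.

\begin{theo}[Theorem \ref{mainthm}]\label{introthm}
For every positive integer $n$, there is an integer $p_n$ such that the canonical volumes of smooth projective $n$-folds of general type over algebraically closed fields of characteristic greater than $p_n$ satisfy the DCC.
\end{theo}

We emphasize that $p_n$ does not depend on a bound for the volume. For $p\le p_n$ we prove only Proposition \ref{introprop} (see Remark \ref{rem:small p}).

Several ideas in the proof come from earlier work. The inductions in Sections \ref{sec:lsc} and \ref{sec:series} are modeled on those of Siu \cite{Siu} and P\u{a}un \cite{Paun}, with Schwede's Frobenius stable sections \cite{Schwede14} in place of $L^2$ extension. Section \ref{sec:birational} combines the gap argument of Ein--K\"uchle--Lazarsfeld \cite{EKL} with Fedder's lemma \cite{Fedder} and $F$-adjunction \cite{Schwede09}. The use of the trace map to produce sections at a point follows Musta\c{t}\u{a}--Schwede \cite{MS} and Cascini--Tanaka--Xu \cite{CTX}.

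\section{Preliminaries}

\subsection{Notation and terminology}
\begin{enumerate}
\item Unless stated otherwise, $k$ is an algebraically closed field of characteristic $p>0$, and $q=p^e$ with $e\ge1$.
\item For a divisor $D$ on a normal projective variety $X$, we write $H^0(D)$ for $H^0(X,\sO_X(D))\subset k(X)$. The product $UV$ of two subspaces of $k(X)$ is the span of the products of their elements.
\item A linear series \textit{separates $s$-jets} at a smooth closed point $x$ if, after a local trivialization, it maps onto $\sO_{X,x}/\fm_x^{s+1}$. It is \textit{birational} if it defines a birational map onto its image.
\item The \textit{volume} of a graded linear series $S=\bigoplus S_m$ on an $r$-dimensional variety is $\vol(S)=\limsup r!\dim S_m/m^r$.
\item We write $\one=(1,\dots,1)$.
\end{enumerate}

\subsection{Volumes}
We use three standard results, all valid in every characteristic.

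\begin{prop}\label{prop:volumes}
Let $X$ be a projective variety of dimension $r$ over $k$.
\begin{enumerate}[label=$(\arabic*)$]
\item $($\cite[Theorem 2.2.15]{Laz}$)$ If $P$ and $H$ are nef Cartier divisors, then $\vol(P-H)\ge P^r-rP^{r-1}\cdot H$.
\item $($\cite{Takagi}, \cite[Theorem 3.3]{LM}$)$ If $D$ is a big Cartier divisor and $\varepsilon>0$, then for $m\gg0$ the series $|mD|$ is birational onto a variety of degree at least $m^r(\vol(D)-\varepsilon)$.
\item $($\cite[Section 2]{LM}, \cite[Theorem 1.6]{KK}$)$ Let $S$ be a graded linear series such that $S_m$ separates $1$-jets at a smooth point $w$ for $m\gg0$. Let $\nu$ be the lexicographic valuation attached to local coordinates at $w$, set
\[
\Gamma=\{(m,\nu(f))\mid 0\ne f\in S_m\}\subset\Z^{r+1},
\]
and let $\Delta\subset\R^r$ be the slice at height one of the closed convex cone spanned by $\Gamma$. Then $\vol(S)=r!\vol(\Delta)$. If $(m_i,\gamma_i)\in\Z^{r+1}$, $m_i\to\infty$, and $\gamma_i/m_i$ converges to an interior point of $\Delta$, then $(m_i,\gamma_i)\in\Gamma$ for $i\gg0$.
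\end{enumerate}
\end{prop}

\subsection{The trace map}\label{subsec:trace}
We refer to \cite[Section 1.3]{BK} for the following facts. For a divisor $D$ on a normal $n$-dimensional variety $X$ over $k$, the iterated Cartier operator gives a map
\[
\Tr^e\colon F^e_*\sO_X(K_X+qD)\to\sO_X(K_X+D).
\]
Let $x_1,\dots,x_n$ be a separating transcendence basis of $k(X)$, and take $K_X=\dv(dx)$, where $dx=dx_1\wedge\dots\wedge dx_n$. Then $\Tr^e$ is the $e$-th iterate of the map
\begin{equation}\label{eq:trace}
\Tr\colon k(X)\to k(X),\qquad \Tr(f)^p=(-1)^n\partial_1^{p-1}\cdots\partial_n^{p-1}f.
\end{equation}
It is \textit{$q^{-1}$-linear}, that is, additive with $\Tr^e(g^qf)=g\Tr^e(f)$. Every $q^{-1}$-linear map of $k(X)$ has the form $f\mapsto\Tr^e(cf)$.

If the $x_i$ are local coordinates at a smooth closed point with maximal ideal $\fm$, then $\Tr^e$ generates $\Hom(F^e_*\sO_X,\sO_X)$ there. It sends $x^{q(\alpha+\one)-\one}$ to $x^\alpha$, and all other monomials to zero. In particular, $\ord_\fm\Tr^e(f)\ge\ord_\fm(f)/q-n$, and $\Tr^e(f)$ is a unit if $f$ generates the socle of $\sO_X/\fm^{[q]}$. Here $J^{[q]}$ denotes the Frobenius power of an ideal $J$; note that $\Tr^e(J^{[q]})\subset J$.

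\begin{lem}[\textup{cf.~\cite{Schwede14}}]\label{lem:S0}
Let $X$ be a smooth projective variety over $k$, and let $\mathcal{B}$ be the kernel of $\Tr\colon F_*\omega_X\to\omega_X$. Let $L$ be an ample divisor with $H^1(X,\mathcal{B}(p^iL))=0$ for all $i\ge0$. Then for every divisor $D$ and all $e\gg0$,
\[
\Tr^e\bigl(H^0(K_X+qL-D)\bigr)\supset H^0(K_X+L).
\]
\end{lem}
\begin{proof}
We may assume that $D$ is effective. As $X$ is smooth, the map $F^{e_0}_*\omega_X(-D)\to\omega_X$ is surjective for some $e_0$. By Serre vanishing, $H^0(K_X+qL-D)$ maps onto $H^0(K_X+p^{e-e_0}L)$ for $e\gg0$. The latter maps onto $H^0(K_X+L)$ by the assumption on $L$.
\end{proof}

\subsection{Varieties of bounded degree in large characteristic}
A non-big divisor may become big after reduction modulo $p$. Part (2) of the next lemma excludes this in the only case that we need.

\begin{lem}\label{lem:large p}
Given positive integers $N$, $d$ and $\Lambda$, there are positive integers $p_0$ and $j$ with the following property. Let $\kappa$ be a separably closed field of characteristic $p>p_0$, and let $V\subset\PP^N_\kappa$ be a geometrically integral subvariety of positive dimension and degree at most $d$. Then there is a birational morphism $Y\to V$ from a smooth projective $\kappa$-variety such that
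\begin{enumerate}[label=$(\arabic*)$]
\item $Y(\kappa)\to V(\kappa)$ is surjective, and
\item if $K_Y$ is big, then $\vol(jK_Y+H)\ge\Lambda$, where $H$ is the pullback of a hyperplane.
\end{enumerate}
\end{lem}
\begin{proof}
The varieties $V$ are parametrized by a scheme of finite type over $\Z$. When $K_Y$ is big, $\vol(jK_Y+H)$ increases with $j$. Thus, by Noetherian induction, it suffices to treat a dense open subset of an integral parameter scheme $T$ dominating $\Spec\Z$. We resolve the generic fiber and shrink $T$ to obtain a simultaneous resolution. The fibers of the maps $Y\to V$ form a bounded family, so they have closed points of bounded degree. If $p$ exceeds this bound, then such points are $\kappa$-rational. This proves (1).

Let $Y_0$ be the geometric generic fiber. If $\vol(jK_{Y_0}+H)$ is unbounded in $j$, then (2) follows from the upper semicontinuity of $h^0$. Suppose that it is bounded. As $H$ is big, $\vol(jK_{Y_0}+2A)$ is then bounded for every ample divisor $A$. Hence the moving parts of $|jK_{Y_0}+A|$ have bounded $A$-degree, and $h^0(jK_{Y_0}+A)$ is bounded. Therefore $K_{Y_0}$ is not pseudo-effective or has numerical dimension $\kappa_\sigma=0$.

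In the first case, $Y_0$ is covered by $K_{Y_0}$-negative curves \cite{BDPP}. In the second case, there is a birational contraction $Y_0\dashrightarrow Y_0'$ with $K_{Y_0'}\equiv0$ (\cite{Druel}, \cite{Gongyo}). Both structures spread out over a finite cover of a dense open subset of $T$. There $K_Y$ is never big, and (2) is vacuous.
\end{proof}

\section{Lower semicontinuity of the canonical volume}\label{sec:lsc}

In this section, we compare the canonical volumes of the members of a family of singular hypersurfaces.

Let $T$ be an affine variety over $k$, and let $G\in\sO(T)[x_1,\dots,x_n,y]$ be a polynomial of total degree $d$ in which $y^d$ has coefficient one. We assume that $G_t$ is irreducible and $\partial G_t/\partial y\ne0$ for every closed point $t\in T$. Let $V_t\subset\PP^{n+1}$ be the corresponding hypersurface.

\begin{thm}\label{thm:lsc}
Suppose that $V_0$ is birational to a smooth projective variety $X_0$ of general type for some closed point $0\in T$. Then for every $\varepsilon>0$, there is a dense open subset $U\subset T$ such that
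\[
\vol(K_{X_t})\ge\vol(K_{X_0})-2\varepsilon
\]
for every closed point $t\in U$ and every smooth projective variety $X_t$ birational to $V_t$.
\end{thm}

\begin{proof}
\textbf{Step 1 (Liftable forms).}
For a divisorial valuation $E$ of $k(V_t)$, let
\[
h(E)=-\min\{0,\ord_Ex_1,\dots,\ord_Ex_n,\ord_Ey\}
\]
be the multiplicity of the hyperplane at infinity along $E$. For integers $j\ge0$ and $a$, set
\[
R_t(j,a)=\{f\in k(V_t)\mid \ord_Ef+j\ord_E(dx)+ah(E)\ge0\text{ for all }E\}.
\]
We have
\begin{equation}\label{eq:rules}
\begin{gathered}
R_t(j,a)R_t(j',a')\subset R_t(j+j',a+a'),\\
\Tr^e\bigl(R_t(1+qj,qa)\bigr)\subset R_t(1+j,a),\qquad 1\in R_t(1,n+1).
\end{gathered}
\end{equation}
The second property is checked on a normal model on which $E$ is a divisor. The third holds because $dx$ is a section of $\omega_{\PP^n}(n+1)$.

Let $\Omega$ be an algebraic closure of $k(T)$, and let $\mathcal{K}$ be the function field of the geometric generic fiber $V_\Omega$. An element of $\mathcal{K}$ is defined over a generically finite cover $T'\to T$, so it can be specialized at general closed points of $T'$. Let $\sR(j,a)\subset\mathcal{K}$ be the $\Omega$-subspace of elements whose specializations lie in $R_t(j,a)$ at all closed points of some dense open subset of $T'$. By \eqref{eq:trace}, $\Tr$ commutes with general specialization. Hence the spaces $\sR(j,a)$ also satisfy \eqref{eq:rules}.

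Choose a valuation ring $\sO$ of $\Omega$ that dominates $\sO_{T,0}$ and has residue field $k$. Let $\sA$ be the local ring of $\sO[x,y]/(G)$ at the generic point of its closed fiber. The ring $\sO[x,y]/(G)$ is free over $\sO$, so each of its nonzero elements is a constant times an element with nonzero reduction. It follows that $\sA$ is a valuation ring of $\mathcal{K}$ with residue field $k(X_0)$, and that $\mathcal{K}^\times=\Omega^\times\sA^\times$. Since $\partial G/\partial y$ is a unit of $\sA$, the derivations $\partial_i$ preserve $\sA$. By \eqref{eq:trace}, $\Tr$ preserves $\sA$ and commutes with reduction.

Let $\sL(j,a)\subset k(X_0)$ be the reduction of $\sR(j,a)\cap\sA$. These $k$-vector spaces again satisfy \eqref{eq:rules}, and $\sL(0,a)$ contains all polynomials in $x,y$ of degree at most $a$.

\textbf{Step 2 (Adding a canonical divisor).}
We work on $X_0$, with $K=K_{X_0}=\dv(dx)$.

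\begin{cln}\label{cln:step}
Let $L$ be a very ample, normally generated divisor on $X_0$ satisfying the hypothesis of Lemma \ref{lem:S0}. If $gH^0(L)\subset\sL(j,a)$ for some $g\in k(X_0)^\times$, then $gH^0(K+L)\subset\sL(j+1,a)$.
\end{cln}
\begin{proof}
Lift a basis of $gH^0(L)$ to elements $s_0,\dots,s_l\in\sR(j,a)\cap\sA$. The ratios $s_i/s_0$ generate a subfield of $\mathcal{K}$ of transcendence degree $n$ over $\Omega$, because their reductions generate $k(X_0)$. So each $z\in\{x_1,\dots,x_n,y\}$ is algebraic over this subfield. Clearing denominators, we find a nonzero element $\varphi$, given by a form of some degree $N$ in the $s_i$, such that each $\varphi z$ satisfies an equation
\[
(\varphi z)^u+P_1(\varphi z)^{u-1}+\dots+P_u=0,
\]
where $P_v$ is a form of degree $vN$ in the $s_i$. These equations persist under general specialization. Since $R_t(Nj,Na)$ is defined by valuations, it follows that $\varphi$ and all the $\varphi z$ lie in $\sR(Nj,Na)$. This means that $\varphi\in\sR(Nj,Na-1)$.

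Put $N'=(n+1)N$. As $1\in\sR(1,n+1)$, we have $\varphi^{n+1}\in\sR(1+N'j,N'a)$. Multiplying by a constant in $\Omega$ and reducing, we obtain a nonzero element $c\in\sL(1+N'j,N'a)$. For $q>N'$, normal generation gives
\[
\sL(1+qj,qa)\supset cg^{q-N'}H^0\bigl((q-N')L\bigr)=g^qH^0(K+qL-D),
\]
where $D=K+N'L+\dv(cg^{-N'})$ does not depend on $q$. We conclude by applying $\Tr^e$ and Lemma \ref{lem:S0}.
\end{proof}

By Proposition \ref{prop:volumes} (2), there are $m\ge1$ and $w_0,\dots,w_n\in H^0(mK)$ such that
\[
m^n(\vol(K)-\varepsilon)\le[k(X_0):k(w_1/w_0,\dots,w_n/w_0)]<\infty.
\]
Choose $L$ so ample that Claim \ref{cln:step} applies to $L+iK$ for $0\le i<m$; this is possible by Fujita vanishing. Taking a common denominator, we find $g\ne0$ and $a\ge0$ with $gH^0(L)\subset\sL(0,a)$. Applying the claim $m$ times gives
\[
gw_iH^0(L)\subset gH^0(L+mK)\subset\sL(m,a).
\]
By induction, $gw_i^\ell H^0(L)\subset\sL(\ell m,a)$ for all $\ell\ge1$. The point is that $a$ does not depend on $\ell$.

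\textbf{Step 3 (Removing the twist).}
Fix $\ell$, put $j=\ell m$, and choose $0\ne\sigma\in H^0(L)$. Lift $g\sigma w_i^\ell$ to $f_i\in\sR(j,a)\cap\sA$. The degree of an extension of valued fields is at least its residue degree, so
\[
j^n(\vol(K)-\varepsilon)\le[\mathcal{K}:\Omega(f_1/f_0,\dots,f_n/f_0)]<\infty.
\]
Consequently, for $t$ in a dense open subset $U\subset T$, there are $f_{0,t},\dots,f_{n,t}\in R_t(j,a)$ that define a generically finite map $V_t\dashrightarrow\PP^n$ of degree at least $j^n(\vol(K)-\varepsilon)$.

Take a normal projective model dominating $X_t$ and $V_t$ on which this map is a morphism. Let $H$ be the pullback of the hyperplane at infinity, and let $P$ be the free divisor with coefficients $-\min_i\ord_Ef_{i,t}$. Then $P^n\ge j^n(\vol(K)-\varepsilon)$, and the pushforward of $P-aH$ to $X_t$ is at most $jK_{X_t}$.

On the normalization of $V_t$, adjunction gives $\dv(dx)\le\dv(\partial G_t/\partial y)+(d-n-2)H$. Hence the functions $(\partial G_t/\partial y)^jf_{i,t}$ are sections of $(jd+a)H$. So $(jd+a)H-P$ is linearly equivalent to an effective divisor, and $P^{n-1}\cdot H\le d(jd+a)^{n-1}$. Proposition \ref{prop:volumes} (1) now yields
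\[
j^n\vol(K_{X_t})\ge\vol(P-aH)\ge j^n(\vol(K)-\varepsilon)-nad(jd+a)^{n-1}.
\]
The assertion follows by taking $\ell$ sufficiently large.
\end{proof}

\section{Graded linear series stable under a $q^{-1}$-linear map}\label{sec:series}

In this section, we bound the volume of a graded linear series $S$ from both sides, assuming that a nonzero $q^{-1}$-linear map $\psi$ and an integer $b\ge1$ satisfy
\begin{equation}\label{eq:stable}
\psi(S_{qm})\subset S_{m+b}\quad\text{for all }m\ge1.
\end{equation}
Here a local trivialization of the line bundle is used to view each $S_m$ inside the function field. We do not assume that $S$ is finitely generated.

\begin{lem}\label{lem:upper}
Let $S$ be a graded linear series on an $r$-dimensional projective variety $W$ over $k$, trivialized at a smooth closed point $w$. Suppose that $S_m$ separates $1$-jets at $w$ for all $m\ge\lambda$, and that \eqref{eq:stable} holds for a generator $\psi$ of $\Hom(F^e_*\sO_{W,w},\sO_{W,w})$. Then
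\[
\lambda^r\vol(S)\le r!\dim S_m\quad\text{for every }m\ge(2r+1)\lambda+2b.
\]
\end{lem}
\begin{proof}
We use the notation of Proposition \ref{prop:volumes} (3). Since $\psi(f)=\Tr^e(uf)$ for a unit $u$, the equality $\nu(f)=q(\alpha+\one)-\one$ implies $\nu(\psi(f))=\alpha$.

Put $m_0=m$ and $m_{i+1}=q(m_i-b)$. Then $m_i/q^i$ converges to a number $\mu\ge m-2b$. If $\alpha\in\Z^r$ and $\alpha+\one$ is an interior point of $\mu\Delta$, then $(m_i,q^i(\alpha+\one)-\one)\in\Gamma$ for $i\gg0$. Applying $\psi$ $i$ times, we get $(m,\alpha)\in\Gamma$.

The body $\lambda\Delta$ contains the standard simplex, so $\mu\Delta\supset\lambda\Delta+[0,2]^r$. Therefore $(m,\lfloor z\rfloor)\in\Gamma$ for every $z\in\lambda\Delta$. The unit cubes based at the points $\lfloor z\rfloor$ cover $\lambda\Delta$, and hence $\dim S_m\ge\vol(\lambda\Delta)$.
\end{proof}

\begin{lem}\label{lem:lower}
Let $Y$ be a smooth projective variety of dimension $r$ over $k$. Let $S$ be a graded linear series on a projective variety birational to $Y$, satisfying \eqref{eq:stable}. Suppose that $S_\lambda$ defines a birational morphism on $Y$, and let $H$ be the pullback of a hyperplane. Then for every integer $j\ge1$,
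\[
(2jb+\lambda)^r\vol(S)\ge\vol(jK_Y+H).
\]
\end{lem}
\begin{proof}
Write $K_Y=\dv(dx)$ and $\psi(f)=\Tr^e(cf)$, and consider the fractional ideal $\fc=\psi(F^e_*\sO_Y)$. We first check that
\begin{equation}\label{eq:root}
c\,\sO_Y\bigl((q-1)K_Y\bigr)\subset\fc^q.
\end{equation}
Let $z_1,\dots,z_r$ be local coordinates, write $dz=u\,dx$, and let $\Tr_z$ be the trace in these coordinates. Then $\fc=u\fc'$, where $\fc'=\Tr_z^e((c/u)\sO_Y)$ is generated by the coefficients of $c/u$ in the monomial basis of $F^e_*\sO_Y$. Thus $c/u\in\fc'^{[q]}$, so $cu^{q-1}\in\fc^q$. This is \eqref{eq:root}.

Choose $H$ in its linear equivalence class so that $S_\lambda$ generates $\sO_Y(H)$. Fix a divisor $L_0$ such that $\fc(L_0)$ is generated by $U=H^0(Y,\fc(L_0))$. Let $h$ be a positive multiple of $q-1$, and put $\rho=hj/(q-1)$. Finally, let $L$ be sufficiently ample with respect to these choices.

Suppose that $gH^0(L')\subset S_m$, where $L'=L-iL_0$ and $0\le i<\rho q$. By normal generation, $g^qH^0(qL')\subset S_{qm}$. Applying $\psi$ and Serre vanishing, we get
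\[
S_{m+b}\supset gH^0(Y,\fc(L'))\supset gUH^0(L'-L_0).
\]
Now start from an inclusion $gH^0(L)\subset S_m$, repeat this step $\rho q$ times, and multiply by $S_\lambda^h$. With $m'=\rho qb+h\lambda$, Serre vanishing and \eqref{eq:root} give
\begin{align*}
S_{m+m'}&\supset gU^{\rho q}S_\lambda^hH^0(L-\rho qL_0)=gH^0\bigl(Y,\fc^{\rho q}(L+hH)\bigr)\\
&\supset gc^\rho H^0\bigl(h(jK_Y+H)\bigr)H^0(L).
\end{align*}
An initial inclusion with $g\ne0$ exists because $S_\lambda$ is birational. By induction on $\ell$, it follows that
\[
\dim S_{m+\ell m'}\ge\dim H^0\bigl(h(jK_Y+H)\bigr)^\ell\quad\text{for all }\ell\ge1.
\]
Since $m'\le h(2jb+\lambda)$, the lemma follows from Proposition \ref{prop:volumes} (2) by letting first $\ell$ and then $h$ tend to infinity.
\end{proof}

\section{Pluricanonical maps in large characteristic}\label{sec:birational}

The goal of this section is the following proposition.

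\begin{prop}\label{prop:birational}
For every positive integer $n$, there are integers $p_n$ and $\lambda_n$ with the following property. If $X$ is a smooth projective $n$-fold of general type over $k$ and $p>p_n$, then $|mK_X|$ is birational for all $m\ge\lambda_n$.
\end{prop}

We use the following notation. Let $\Omega$ be an algebraic closure of $k(X)$, and let $x\in X(k(X))\subset X(\Omega)$ be the tautological point. Set $R_m=H^0(X_\Omega,mK_{X_\Omega})$. Let $\lambda$ be the least positive integer such that $R_m$ is birational and separates $1$-jets at $x$ for all $m\ge\lambda$. Taking products, we see that there is a neighborhood of $x$ on which $R_m$ separates $s$-jets whenever $s\ge1$ and $m\ge s\lambda$.

For $\tau>0$, let $B(\tau)\subset X_\Omega$ be the common zero locus of all sections $f\in R_m$, $m\ge1$, with $\ord_xf\ge\tau m$. The sets $B(\tau)$ contain $x$ and increase with $\tau$. Each of them is cut out by such sections of a single degree.

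\subsection{Two auxiliary lemmas}
An ideal $J$ of finite colength in a local ring $\sO$ is called \textit{irreducible} if $\sO/J$ is Gorenstein. We will use such ideals as follows. Let $\sO/\fb$ be an Artinian quotient with a chosen coefficient field, and let $\ell$ be a nonzero linear functional on it. The largest ideal $J$ contained in $\ker\ell$ is irreducible, and $\ell$ is nonzero on the socle of $\sO/J$. Hence:
\begin{itemize}
\item[$(*)$] A subset of $\sO$ spans $\sO/\fb$ over the coefficient field if it contains a generator of the socle of $\sO/J$ for every irreducible ideal $J\supset\fb$.
\end{itemize}
Suppose that $\sO$ is regular with parameters $y_1,\dots,y_l$, and that $\theta$ generates the socle of $\sO/J$. By the flatness of Frobenius, $J^{[q]}$ is irreducible, and the socle of $\sO/J^{[q]}$ is generated by $\theta^q(y_1\cdots y_l)^{q-1}$.

\begin{lem}\label{lem:socle}
Let $W\subsetneq X_\Omega$ be a subvariety containing $x$, and let $(\sO,I)$ be the local ring of $X_\Omega$ at its generic point. Suppose that a subspace $E\subset R_{m_0}$ generates an $I$-primary ideal $\fa$. Then there is an integer $\beta_0$ with the following property. Let $J\subset\sO$ be an irreducible ideal, let $q$ be a power of $p$, and let $i$ be the largest integer with $\fa^i\not\subset J^{[q]}$. For every $\beta\ge im_0+\beta_0$, some $s\in R_\beta$ generates the socle of $\sO/J^{[q]}$ and is divisible by a product of $i$ elements of $E$.
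\end{lem}
\begin{proof}
The map defined by $R_\lambda$ is an embedding near $x$, so $I$ is generated by elements of some $R_h$. Choose $l$ with $I^l\subset\fa$, and put $\beta_0=lh+\lambda$. Some product of $i$ elements of $E$ is nonzero in $\sO/J^{[q]}$, and it is killed there by $I^l$. Multiplying it by fewer than $l$ generators of $I$, we reach a nonzero element of the socle. We then adjust the degree using a section that does not vanish at $x$.
\end{proof}

\begin{lem}\label{lem:isolated}
If $x$ is an isolated point of $B(\tau)$, then $\lambda\le(n+2)\bigl((n+1)/\tau+3\bigr)$.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem:socle} to $W=\{x\}$ and to a space $E\subset R_{m_0}$ of sections of order at least $\tau m_0$ that cuts out $B(\tau)$. Take $q\ge\beta_0$. If $J\supset\fm_x^2$, then $J^{[q]}\supset\fm_x^{(n+1)q}$, so $im_0\le(n+1)q/\tau$. We may thus take $\beta=1+q(m-1)$ for any $m\ge\lambda'=\lceil(n+1)/\tau\rceil+2$. Then $\Tr^e(s)\in R_m$ generates the socle of $\sO/J$. By $(*)$, $R_m$ separates $1$-jets at $x$ for all $m\ge\lambda'$.

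Let $U$ be a neighborhood of $x$ on which this remains true and on which $R_\lambda$ defines an embedding. It suffices to show that $R_m$ separates any two points $z\ne z'$ of $U$ when $m\ge(n+2)\lambda'$. This is clear if $R_{\lambda'}$ separates them. Otherwise, choose $f_1,\dots,f_n\in R_{\lambda'}$ generating $\fm_z$; they also vanish at $z'$. For $q\gg0$, there is a section $g$ with $g(z)\ne0$ and $g(z')=0$ such that $s=g(f_1\cdots f_n)^{q-1}$ has degree $1+q(m-1)$. Then $s$ generates the socle modulo $\fm_z^{[q]}$ and lies in $\fm_{z'}^{[q]}$. So $\Tr^e(s)\in R_m$ vanishes at $z'$ but not at $z$.
\end{proof}

\subsection{Growth of the base loci}
The main step is to show that, when $\lambda$ is large, a component of $B(\tau)$ cannot remain a component over a long range of $\tau$.

\begin{lem}\label{lem:gap}
Given positive integers $n$ and $M$, there is an integer $M'>M$ with the following property. If $p$ and $\lambda$ are sufficiently large in terms of $n$ and $M$, then $B(M/\lambda)$ and $B(M'/\lambda)$ have no common irreducible component $W$ with $x\in W$ and $0<\dim W<n$.
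\end{lem}

\begin{proof}
Put
\[
N=\bigl((2n+3)M\bigr)^n,\qquad d=n!\,N,\qquad\Lambda=2^nd+1.
\]
Let $p_0$ and $j$ be given by Lemma \ref{lem:large p}, and assume that $p>\max\{p_0,N\}$. Choose $M'$, and then a lower bound for $\lambda$, so that
\begin{equation}\label{eq:choice}
\frac{(2n+3)M}{M'-M}+\frac3\lambda\le\min\Bigl\{\frac1{N+1},\frac1{2j}\Bigr\}.
\end{equation}
Suppose by contradiction that $W$ exists. Let $r=\dim W$, and let $(\sO,I)$ be the local ring of $X_\Omega$ at the generic point of $W$.

\textbf{Step 1 (Sections with prescribed behavior along $W$).}
Let $E\subset R_{m_0}$ be a space of sections of order at least $M'm_0/\lambda$ at $x$ that cuts out $B(M'/\lambda)$. We apply Lemma \ref{lem:socle} with a fixed $q\ge\beta_0+m_0$. For an irreducible ideal $J$, let $i_J$ be the integer in that lemma. Let $s_J$ be the resulting section of the least admissible degree $\beta_J\equiv1\pmod q$. We obtain maps
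\[
\psi_J\colon R_{qm}\to R_{m+b_J},\qquad f\mapsto\Tr^e(s_Jf),
\]
where $b_J=1+(\beta_J-1)/q\le i_Jm_0/q+3$.

Let $y_1,\dots,y_{n-r}$ generate $I$, and let $\theta$ generate the socle of $\sO/J$. Then
\[
s_J\equiv u\,\theta^q(y_1\cdots y_{n-r})^{q-1}\pmod{J^{[q]}}
\]
for a unit $u\in\sO$. At a general closed point $w\in W$, complete the $y_i$ to local coordinates by adding $t_1,\dots,t_r$. Since $R_{qn\lambda}$ separates $qn$-jets at $w$, it contains an element $f\equiv(t_1\cdots t_r)^{q-1}\pmod{\fm_w^{[q]}}$. Then $\Tr^e(u(y_1\cdots y_{n-r})^{q-1}f)$ is a unit at $w$. Hence
\[
\sigma_J=\psi_J(f)\in R_{n\lambda+b_J}
\]
generates the socle of $\sO/J$.

Put $a=i_Im_0/q$ and $b=b_I\le a+3$. We have $\ord_xs_I\ge M'aq/\lambda$. On the other hand, $\sigma_I$ does not vanish on $W\subset B(M/\lambda)$. Therefore
\[
\frac{M'a}{\lambda}-n\le\ord_x\sigma_I<\frac M\lambda(n\lambda+a+3).
\]
This gives $a/\lambda\le(2n+3)M/(M'-M)$, and \eqref{eq:choice} yields
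\begin{equation}\label{eq:small}
(N+1)(a+3)\le\lambda,\qquad 2jb\le\lambda.
\end{equation}
If $J\supset I^{N+1}$, then $\fa^{(N+1)(i_I+1)}\subset(I^{N+1})^{[q]}\subset J^{[q]}$. In this case $b_J\le(N+1)(a+1)+3\le\lambda$.

From now on, let $m=(2n+3)\lambda$. Multiplying the $\sigma_J$ by sections that do not vanish on $W$ and using $(*)$, we conclude that $R_m$ spans $\sO/I^{N+1}$ over a coefficient field containing $\Omega$.

\textbf{Step 2 (The field of definition and the degree of $W$).}
Let $E'\subset R_m$ be the space of sections of order at least $(2n+3)M$ at $x$. It is defined over $k(X)$ and has codimension at most $N$. Its elements vanish on $W$, because $W\subset B(M/\lambda)$. Let $\fb\subset\sO$ be the ideal generated by $E'$. By Step 1, $\sO/(\fb+I^{N+1})$ has length at most $N$. Nakayama's lemma then gives $I^N\subset\fb$, so $\sO/\fb$ has length at most $N$.

Thus $W$ is a component of multiplicity at most $N<p$ of a scheme defined over $k(X)$. Let $\kappa\subset\Omega$ be the separable closure of $k(X)$. The geometric multiplicity of an integral $\kappa$-scheme is a power of $p$. It follows that $W$ descends to a geometrically integral subvariety $W_\kappa\subset X_\kappa$.

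Let $S$ be the restriction of $\bigoplus_lR_l$ to $W$. Since $s_II\subset I^{[q]}$, the map $\psi_I$ sends $I$ into $I$. It induces a $q^{-1}$-linear map $\psi$ of the function field of $W$, which is nonzero because $\sigma_I\notin I$, and which satisfies \eqref{eq:stable}. At a general point $w\in W$, the hypotheses of Lemma \ref{lem:upper} hold. As $b\le\lambda$ and $\dim S_m\le N$, we obtain
\begin{equation}\label{eq:upper}
\lambda^r\vol(S)\le d.
\end{equation}
Let $\phi$ be the map defined by $|\lambda K_X|$, and let $V$ be the closure of $\phi(W_\kappa)$. Then $V$ is birational to $W_\kappa$, spans a linear space of dimension less than $N$, and has degree at most $d$ by \eqref{eq:upper}. Let $Y\to V$ be the resolution given by Lemma \ref{lem:large p}.

\textbf{Step 3 ($Y$ is of general type).}
Consider the rational map $\rho\colon Y\dashrightarrow W_\kappa\to X$ over $k$. By Lemma \ref{lem:large p} (1), there is a point $y\in Y(\kappa)$ over $\phi(x)$. Since $\phi$ is an embedding near $x$, the map $\rho$ is defined at $y$, and the composite
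\[
\Spec\kappa\xrightarrow{\,y\,}Y\dashrightarrow X
\]
is given by the separable algebraic extension $k(X)\subset\kappa$. Hence the map $\rho^*\Omega^1_{X/k}\to\Omega^1_{Y/k}$ of locally free sheaves has rank $n$ at $y$, and so also at the generic point.

We have an exact sequence
\[
0\to\Omega^1_{\kappa/k}\otimes_\kappa\sO_Y\to\Omega^1_{Y/k}\to\Omega^1_{Y/\kappa}\to0.
\]
The map $\rho^*\Omega^1_{X/k}\to\Omega^1_{Y/\kappa}$ is generically surjective, since $Y$ is birational to a subvariety of $X_\kappa$. Taking $n$-th exterior powers, we get a nonzero map
\[
\rho^*\omega_X\to\omega_{Y/\kappa}\otimes_\kappa\textstyle\bigwedge^{n-r}\Omega^1_{\kappa/k}.
\]
Some component of it is a nonzero map $\rho^*\omega_X\to\omega_{Y/\kappa}$, defined outside a subset of codimension two. So $|\lambda K_Y|$ contains a birational subseries, and $K_Y$ is big.

\textbf{Step 4 (Conclusion).}
By \eqref{eq:small}, Lemma \ref{lem:lower} and Lemma \ref{lem:large p} (2),
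\[
(2\lambda)^r\vol(S)\ge(2jb+\lambda)^r\vol(S)\ge\vol(jK_Y+H)\ge\Lambda>2^nd.
\]
This contradicts \eqref{eq:upper}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:birational}]
Put $M_0=2(n+1)(n+2)$. For $0\le i<n$, let $M_{i+1}$ be the integer $M'$ given by Lemma \ref{lem:gap} for $M=M_i$. We derive a contradiction, assuming that $p$ and $\lambda$ are both sufficiently large in terms of $n$.

By Lemma \ref{lem:isolated}, the set $B(M_0/\lambda)$ has a component $W_0\ni x$ of positive dimension as soon as $\lambda>6(n+2)$. Choose components $W_i$ of $B(M_i/\lambda)$ with $W_0\subset W_1\subset\dots\subset W_n$. By Lemma \ref{lem:gap}, these inclusions are strict until $X_\Omega$ is reached. So $B(M_n/\lambda)=X_\Omega$. This means that no nonzero element of $R_m$ has order at least $M_nm/\lambda$ at $x$, and therefore $\vol(\lambda K_X)\le M_n^n$.

After a general projection, a subseries of $|\lambda K_X|$ maps $X$ birationally onto a hypersurface $V\subset\PP^{n+1}$ of degree at most $M_n^n$. Apply Lemma \ref{lem:large p} to $V$ with $\Lambda=(2M_n)^n+1$. The resulting integer $j$ depends only on $n$, so we may assume that $\lambda\ge j$. The smooth variety $Y$ is birational to $X$, and $\lambda K_Y-H$ is linearly equivalent to an effective divisor. Thus
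\[
\Lambda\le\vol(jK_Y+H)\le(j+\lambda)^n\vol(K_X)\le(2M_n)^n,
\]
a contradiction.
\end{proof}

\section{Proof of the Main Theorem}

We first treat birationally bounded families, with no restriction on the characteristic.

\begin{prop}\label{prop:bounded}
Fix positive integers $n$ and $d$. Let $X$ range over the smooth projective $n$-folds of general type, over algebraically closed fields of positive characteristic, that are birational to a projective variety of degree at most $d$. Then the volumes $\vol(K_X)$ satisfy the DCC.
\end{prop}
\begin{proof}
Suppose by contradiction that $\vol(K_{X_1})>\vol(K_{X_2})>\cdots$. After general projections and passing to a subsequence, we may assume that the $X_i$ are birational to hypersurfaces of the same degree $d$. In general coordinates, their equations $G_i$ are monic of degree $d$ in $y$ and satisfy $\partial G_i/\partial y\ne0$. Such geometrically irreducible equations are parametrized by a scheme $\mathcal{H}$ of finite type over $\Z$.

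\textbf{Step 1 (The case of a fixed characteristic).}
Suppose that infinitely many $X_i$ have the same characteristic. Passing to a subsequence and extending the ground fields, we may assume that all $X_i$ are defined over one field $k$. Let $t_i\in\mathcal{H}_k$ be the point given by $G_i$, and let $T\subset\mathcal{H}_k$ be minimal among the closed subsets that contain $t_i$ for infinitely many $i$. Then $T$ is irreducible. We discard the indices with $t_i\notin T$, so that each dense open subset of $T$ contains $t_i$ for all $i\gg0$.

Apply Theorem \ref{thm:lsc} to an affine neighborhood of $t_1$ in $T$, with $2\varepsilon=\vol(K_{X_1})-\vol(K_{X_2})$. We obtain $\vol(K_{X_i})\ge\vol(K_{X_2})$ for $i\gg0$, a contradiction.

\textbf{Step 2 (The case of unbounded characteristic).}
Otherwise, the characteristics tend to infinity. Choose $T\subset\mathcal{H}$ in the same way. It dominates $\Spec\Z$, so after shrinking $T$ the family of hypersurfaces has a simultaneous resolution $\mathcal{Y}\to T$. By Proposition \ref{prop:birational}, the $\lambda_n$-canonical map is birational on a dense set of fibers. By generic base change, the generic fiber is therefore of general type, and it has a canonical model by \cite{BCHM}. This model, together with a common resolution, spreads out over a dense open subset of $T$. The canonical volume of the fibers is constant there, so $\vol(K_{X_i})$ is constant for $i\gg0$. This is again a contradiction.
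\end{proof}

\begin{cor}\label{cor:fixed m}
Fix positive integers $n$ and $m$. Let $X$ range over the smooth projective $n$-folds, over algebraically closed fields of positive characteristic, for which $|mK_X|$ is birational. Then the volumes $\vol(K_X)$ satisfy the DCC.
\end{cor}
\begin{proof}
The terms of a decreasing sequence are bounded by some $v$, and then the $m$-canonical images have degree at most $m^nv$. Hence Proposition \ref{prop:bounded} applies.
\end{proof}

\begin{thm}\label{mainthm}
Let $p_n$ be as in Proposition \ref{prop:birational}. The canonical volumes of smooth projective $n$-folds of general type over algebraically closed fields of characteristic greater than $p_n$ satisfy the DCC.
\end{thm}
\begin{proof}
By Proposition \ref{prop:birational}, this follows from Corollary \ref{cor:fixed m} with $m=\lambda_n$.
\end{proof}

\begin{rem}\label{rem:small p}
The assumption $p>p_n$ enters only through Proposition \ref{prop:birational}. There it is used to descend $W$ to a separable extension and to apply Lemma \ref{lem:large p}, both for varieties of degree bounded in terms of $n$. Our argument gives no explicit value of $p_n$. By Corollary \ref{cor:fixed m}, Conjecture \ref{conj} holds in full as soon as the pluricanonical maps of $n$-folds are uniformly birational in each of the finitely many remaining characteristics.
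\end{rem}

\end{document}
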